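# The rational stable range for morphisms between projective spaces, and the first non-trivial cohomology of the moduli space of endomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the space of morphisms of degree $d$ from $\mathbb P^m$ to $\mathbb P^n$, where $2\le m\le n$. By Mostovoy's extension of a theorem of Segal, its cohomology agrees with that of the space of continuous maps in a range of degrees, known to be at least about $(2n-2m+1)d$. We determine the true range for rational cohomology and large $d$. The cohomology is stable below degree $6nd-2n-6m-6$, and in that degree it is the Hodge structure of cusp forms of weight $3d+1$. This range is exact for odd $d$, and exact up to an additive constant for even $d$. It follows that the moduli space of endomorphisms of $\mathbb P^n$ of large degree is not rationally acyclic for any $n\ge2$, although it is for $n=1$.

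## 1. Introduction

Let $\mathrm{Hol}_d\subset\mathrm{Map}_d$ be the spaces of holomorphic and continuous maps $\mathbb P^m\to\mathbb P^n$ of degree $d$. For $m=1$, Segal proved that the inclusion is a homotopy equivalence up to dimension $(2n-1)d$ [Seg79]. For $2\le m\le n$, Mostovoy proved that it is a homology equivalence in a range growing with $d$ [Mos06, Mos12]. The best range known to us is $(2n-2m+1)d+O(1)$ [MM12, Aum24]. For endomorphisms, this is about $d$.

With rational coefficients and $m=1$, there is no unstable cohomology at all [CCMM91]. Correspondingly, the moduli space of rational maps of $\mathbb P^1$ is rationally acyclic [BFN22]. To our knowledge, for $m\ge 2$ it has remained open whether unstable rational classes exist for large $d$, and where they begin. We answer both questions.

Fix $2\le m\le n$ and put $r=n+1$. Let $S_d$ be the space of forms of degree $d$ on $X=\mathbb P^m$. Let
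$$U\subset V=S_d^{\,r}$$
be the open set of $r$-tuples without a common zero, so that $\mathrm{Hol}_d=U/\mathbb C^\times$. All cohomology has rational coefficients.

Let $\Lambda$ be the exterior algebra on generators of degrees $2n+1-2j$, for $0\le j\le m$. Let
$$\mathsf S[k]=H^1_{\rm par}(\mathrm{SL}_2(\mathbb Z),\mathrm{Sym}^{k-2}\mathbb Q^2)$$
be the Hodge structure of cusp forms of weight $k$. It has types $(k-1,0)$ and $(0,k-1)$. It is zero for odd $k$ and non-zero for even $k\ge16$. Put
$$i_0=6nd-2n-6m-6 .$$

**Theorem A.** *There are constants $d_0$ and $C_0$, depending only on $m$ and $n$, such that the following holds for $d\ge d_0$.*

1. *$H^i(U)\cong\Lambda^i$ for $i<i_0$.*
2. *$H^{i_0}(U)\cong\mathsf S[3d+1](-i_0/2)$ as a mixed Hodge structure.*
3. *If $d$ is even, some $H^i(U)$ with $i_0<i\le i_0+C_0$ has a non-zero Hodge component of type $(p,q)$ with $p-q=3d-1$.*

*Consequently, the first non-zero group $H^j(\mathrm{Map}_d,\mathrm{Hol}_d)$ has $j=i_0+1$ if $d$ is odd, and $i_0+1<j\le i_0+C_0+1$ if $d$ is even.*

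In particular, the slope $6n$ of the stable range does not depend on $m$.

Our second result concerns the case $m=n$. Let $M_d^n$ be the quotient of $\mathrm{Hol}_d$ by the conjugation action of $\mathrm{PGL}_{n+1}(\mathbb C)$. This is the moduli space of dynamical systems of degree $d$ on $\mathbb P^n$.

**Theorem B.** *Let $n\ge2$, let $d$ be sufficiently large, and put $i_0=6nd-8n-6$. Then*
$$H^i(M^n_d)=0\quad\text{for }0<i<i_0,\qquad H^{i_0}(M^n_d)\cong\mathsf S[3d+1](-i_0/2).$$
*For either parity of $d$, the cohomology of $M_d^n$ is not of Tate type, and its first non-zero group of positive degree lies in degree $6nd+O(1)$.*

The classes in degree $i_0$ have a geometric source. The $3d$ points cut out on a plane cubic by a form of degree $d$ impose only $3d-1$ conditions on $S_d$. Smaller dependent sets exist on lines and conics, but they contribute nothing to rational cohomology.

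We do not compute $d_0$. For even $d$, we do not determine the exact first unstable degree.

### Related work

Our spectral sequence is a form of Vassiliev's resolution of a discriminant [Vas99], truncated as in [Mos12]. See [DH24] for a sheaf-theoretic treatment.

Subvarieties of low degree are known to control error terms in related counting problems. This was shown by Bruce and Erman for systems of parameters over finite fields [BE19], and by Banerjee for motives of discriminant complements [Ban24]. Banerjee also proves a Cayley–Bacharach theorem of the same kind as our Lemma 3.1. Lemma 4.2 is a weak cancellation statement in the spirit of [Saw21].

The passage from $U$ to $M^n_d$ is a division theorem in the sense of [PS03, GK17]. We obtain it from the relations given by an equivariant Euler class under integration along the fibre, a technique used for plane quartics in [DG26].

### Strategy of the proofs

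Section 2 constructs the stable classes and reduces both theorems to parts (1)–(3) of Theorem A. Section 3 shows that dependent sets of $O(d)$ points lie on curves of bounded degree. Section 4 estimates the sign-twisted cohomology of configurations on such curves. Section 5 uses this to bound every term of the spectral sequence, and Section 6 identifies the surviving classes.

Throughout, $O(1)$ denotes a quantity bounded in terms of $m$ and $n$, and $d$ is large in terms of $m$ and $n$. We write
$$D=\dim V,\qquad N=3d,\qquad K=8nd .$$

## 2. The stable classes

Let $U^{\rm top}\supset U$ be the space of nowhere vanishing continuous sections of $\mathcal O(d)^r$.

**Proposition 2.1.** *We have $H^*(U^{\rm top})\cong\Lambda$, and the restriction $H^*(U^{\rm top})\to H^*(U)$ is injective.*

*Proof.* Since $r>m$, the sphere bundle of $\mathcal O(d)^r$ has zero Euler class. It is therefore rationally the trivial fibration with fibre $K(\mathbb Q,2r-1)$. The first claim follows from Thom's description of spaces of maps to an Eilenberg–MacLane space [Tho57].

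Let $G=\mathrm{GL}_r(\mathbb C)$ act on the target, with universal Chern classes $c_k$, and let $\zeta=c_1(\mathcal O(1))$. The equivariant bundle $\mathbb C^r\otimes\mathcal O(d)$ on $U^{\rm top}\times X$ has a nowhere vanishing invariant section. Hence its Euler class $\sum_k c_k(d\zeta)^{r-k}$ is zero. Multiplying by $\zeta^{m-j}$ and integrating along $X$ gives $c_{r-j}=0$ in $H^*_G(U^{\rm top})$ for $0\le j\le m$.

The primitive generator of $H^{2k-1}(G)$ transgresses to $c_k$. So the image of restriction along an orbit map $G\to U\subset U^{\rm top}$ contains these generators for $r-m\le k\le r$. They generate an algebra of the same dimension as $\Lambda$. ∎

Since $\mathrm{Map}(X,\mathbb C^\times)\simeq\mathbb C^\times$, we have $U^{\rm top}/\mathbb C^\times\simeq\mathrm{Map}_d$. By the Gysin sequence, the pairs $(U^{\rm top},U)$ and $(\mathrm{Map}_d,\mathrm{Hol}_d)$ have the same first non-zero cohomology group. Thus the last assertion of Theorem A follows from parts (1)–(3).

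**Proposition 2.2.** *If $m=n$ and $d\ge2$, then $H^*(U)\cong H^*(M_d^n)\otimes\Lambda$ as a module over $H^*(M^n_d)$.*

*Proof.* Let $G=\mathrm{GL}_r(\mathbb C)$ now act on $U$ by conjugation. The action is proper with finite stabilisers, and its quotient is $M^n_d$ [Lev11]. So $H^*_G(U)=H^*(M_d^n)$.

The ring $H^*_G(U\times X)$ is free over $H_G^*(U)$ on $1,\zeta,\dots,\zeta^n$, with the relation $\sum c_k\zeta^{r-k}=0$. The Euler class $\sum c_k(d\zeta)^{r-k}$ again vanishes. Therefore
$$\sum_{k\ge1}(d^{r-k}-d^r)\,c_k\,\zeta^{r-k}=0,$$
and $c_k=0$ for all $k\ge1$. So the Leray–Hirsch theorem applies to $G\to U\to U_{hG}$, and $H^*(G)\cong\Lambda$. ∎

As $H^*(G)$ is of Tate type, Theorem B follows from Theorem A and Proposition 2.2.

## 3. Dependent sets of points

For a subscheme $Y\subset X$, let $\operatorname{rk}_tY$ be the number of conditions that it imposes on $S_t$. The *defect* of a finite set $Z$ is $\delta_t(Z)=|Z|-\operatorname{rk}_tZ$. A *$t$-circuit* is a minimal set of positive defect. We omit $t$ when $t=d$.

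A *curve* is reduced, projective and of pure dimension one. We write $\nu(\Gamma)$ for the number of irreducible components of a curve $\Gamma$.

Curves of degree $O(1)$, together with their limits in the Hilbert scheme, form a bounded family. For a member $\Gamma$ of this family, the ideal is generated in degree $O(1)$. For large $t$, the map $S_t\to H^0(\mathcal O_\Gamma(t))$ is onto and $H^1(\mathcal O_\Gamma(t))=0$. In particular, $\operatorname{rk}\Gamma=d\deg\Gamma+\chi(\mathcal O_\Gamma)$.

Distinct irreducible curves of degree $O(1)$ meet in $O(1)$ points. This gives the following fact.

> $(*)$ If $|Z|\le K$, only $O(1)$ irreducible curves of degree $O(1)$ contain at least $d/2$ points of $Z$.

**Lemma 3.1.** *There is a constant $\beta$ such that the following holds for large $t$. Every $t$-circuit $Z$ with $|Z|\le9nt$ lies on a curve of degree at most $\beta$, each irreducible component $C$ of which contains at least $t\deg C-\beta$ points of $Z$.*

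*Proof.* Choose lifts of the points of $Z$. Let $L_j\subset\mathbb C^Z$ be the image of $S_j$, and let $h(j)=\dim L_j$. We use Kneser's theorem for subspaces of $\mathbb C^Z$ under the coordinatewise product [MZ15]: for non-zero subspaces $A$ and $B$,
$$\dim AB\ge\dim A+\dim B-\dim\{x: xAB\subset AB\}.$$
The space $L_t$ is a hyperplane whose equation has no zero coefficient, so only scalars stabilise it. The same then holds for $L_j$ with $j\le t$. Hence $h(j+a)\ge h(j)+h(a)-1$ whenever $j+a\le t$, and
$$\lfloor t/a\rfloor\,(h(a)-1)\le|Z| .$$

Take $a=36n$. Then $h(a)\le a^2/2+1<\binom{a+2}2$. So the base locus of the forms of degree $a$ through $Z$ contains no surface. By Bézout's inequality, the degrees of its components add up to at most $a^m$.

Take a minimal union of these components that contains $Z$, and let $C$ be one of its members. Some $z\in Z\cap C$ lies on no other member. There is a form of degree $a^m$ that vanishes on the other members but not at $z$. Multiplying by it shows that $Z\cap C$ is dependent in degree $t'=t-a^m$.

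So $C$ is a curve, and $H^1(\mathcal I(t'))\ne0$, where $\mathcal I\subset\mathcal O_C$ is the ideal of $Z\cap C$. By duality, $\mathcal I(t')$ embeds in $\omega_C$. Comparing Euler characteristics gives $|Z\cap C|\ge t'\deg C+2\chi(\mathcal O_C)$. ∎

An effective one-cycle $C$ is *overfull* for $Z$ if $|Z\cap C|>d\deg C$. We call $Z$ *admissible* if it has no overfull cycle, or equivalently no overfull irreducible curve. This is an open condition. A form of degree $d$ through $Z$ vanishes on every overfull irreducible curve.

**Corollary 3.2.** *Let $Z$ be admissible with $|Z|\le K$, and let $t=d-O(1)$. Then $\delta_t(Z)=O(1)$. If $\delta_t(Z)>0$, some curve of degree $O(1)$ contains at least $d-O(1)$ points of $Z$.*

*Proof.* The second claim follows from Lemma 3.1. By $(*)$, only $O(1)$ irreducible curves can occur in that lemma. Removing $O(1)$ points from each of them leaves a set without circuits. ∎

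For $s\in V$, let $Z(s)$ be its set of common zeros. For a subscheme $\Gamma$, let $V_\Gamma\subset V$ be the space of tuples vanishing on $\Gamma$.

**Lemma 3.3.** *Let $\Gamma$ be empty or a member of the bounded family above, and let $b\le K$. The set of $s\in V_\Gamma$ with at least $b$ isolated zeros outside $\Gamma$ has codimension at least $b$ in $V_\Gamma$.*

*Proof.* A set $Z$ of $b$ such zeros is admissible. Some form of degree $c=O(1)$ vanishes on $\Gamma$ and at no point of $Z$. So $Z$ imposes at least $r(b-\delta_{d-c}(Z))$ conditions on $V_\Gamma$.

The sets $Z$ of defect zero vary in dimension at most $mb$. By Corollary 3.2, the others have defect $O(1)$. Since $m\ge2$, they vary in dimension at most $mb-d+O(1)$. In both cases the pairs $(s,Z)$ vary in dimension at most $\dim V_\Gamma-(r-m)b$. ∎

For a reduced plane cubic $\Gamma$, let $F_\Gamma$ be the variety of reduced divisors in $|\mathcal O_\Gamma(d)|$ supported on the smooth locus. Each such divisor has $N$ points.

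**Lemma 3.4.**

1. *Curves of degree three fall into finitely many families $\mathcal F$. On each of them $\nu$ and $\chi=\chi(\mathcal O_\Gamma)\ge0$ are constant, and $\dim\mathcal F+\nu\le3m+4+m\chi$.*
2. *An admissible subset $Z$ of a curve $\Gamma$ of degree at most three is dependent if and only if $\Gamma$ is a plane cubic and $Z\in F_\Gamma$. In that case $\delta(Z)=1$.*

*Proof.* (1) Plane cubics have $\chi=0$. Those with $1$, $2$, $3$ components vary in dimension $3m+3$, $3m+1$, $3m$ respectively. For any other curve of degree at most three, $\chi$ is the number of connected components. For non-planar cubics with $\chi=1,2,3$, the dimension is at most $4m$, $5m-3$, $6m-6$ respectively.

(2) Let $\mathcal I\subset\mathcal O_\Gamma$ be the ideal of $Z$. Then $\delta(Z)=\dim\mathrm{Hom}(\mathcal I(d),\omega_\Gamma)$. A non-zero homomorphism is generically non-zero exactly on a subcurve $\Gamma_1$, and it embeds $\mathcal I\mathcal O_{\Gamma_1}(d)$ in $\omega_{\Gamma_1}$. Hence
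$$2\chi(\mathcal O_{\Gamma_1})\le|Z\cap\Gamma_1|-d\deg\Gamma_1\le0 .$$
So $\Gamma_1=\Gamma$ is a plane cubic, equality holds, and $\mathcal I(d)\cong\omega_\Gamma\cong\mathcal O_\Gamma$. In particular $\mathcal I$ is invertible, so $Z$ avoids the singular points. The converse and the value of $\delta$ follow from the same formula. ∎

Next we attach a single curve to each dependent set. The *deficit* of an effective one-cycle $\Gamma$ is $d\deg\Gamma-|Z\cap\Gamma|$. Fix $E\ge\max(\beta,8n)$. Fix $\gamma\ge E^2$ that bounds the deficits of the curves given by Lemma 3.1 for $t=d$. A cycle of degree $e\in[1,2E]$ is *nearly full* if its deficit is at most $3^e\gamma$.

**Lemma 3.5.** *Let $Z$ be admissible and dependent, with $|Z|\le K$. There is a nearly full curve $\Gamma(Z)$, of degree between $3$ and $E$, that contains all nearly full cycles and all circuits of $Z$. Its degree is upper semicontinuous in $Z$. It varies continuously in the Chow variety where its degree is constant.*

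*Proof.* By admissibility, a nearly full cycle is reduced, and passing to a subcurve does not increase the deficit. Since $|Z|\le K$, a nearly full cycle has degree at most $8n$.

The deficit of a union of two nearly full curves is therefore at most the sum of their deficits plus $E^2$. If neither contains the other, the union has larger degree than both, so it is nearly full. Thus there is a largest nearly full curve. It contains every circuit by Lemma 3.1, and its degree is at least three by Lemma 3.4.

The last two claims hold because being nearly full is a closed condition and Chow varieties are compact. ∎

## 4. Configurations on curves

Let $B_k(Y)$ be the space of $k$-element subsets of a variety $Y$, and let $\pm\mathbb Q$ be its sign local system. The diagonals of $Y^k$ contribute nothing to the sign-isotypic part of cohomology. Hence
$$H_c^*(B_k(Y),\pm\mathbb Q)=H^*_c(Y^k)^{\rm sgn}=\textstyle\bigwedge^kH^*_c(Y).\tag{4.1}$$
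The last power is graded: it is exterior on even classes and symmetric on odd ones.

Let $\Gamma$ be a curve, and let $P\subset\Gamma$ be a finite set containing its singular points. Stratify $B_a(\Gamma)$ by recording $Z\cap P$ and the number of points of $Z$ on each component of $\Gamma\setminus P$. We call these the *counting strata*.

**Lemma 4.1.** *On a counting stratum, $H^t_c(-,\pm\mathbb Q)$ vanishes for $t>a+\nu(\Gamma)$. It vanishes for all $t$ if at least three points lie on a component of $\Gamma\setminus P$ isomorphic to $\mathbb P^1$ or $\mathbb A^1$.*

*Proof.* Apply (4.1) to each component. ∎

Conditions on the divisor class still leave some cancellation.

**Lemma 4.2.** *Let $\overline C$ be a smooth projective connected curve of genus $g$. Let $\mathfrak m>0$ be a modulus on it, with generalised Jacobian $J$, and put $C=\overline C\setminus\operatorname{supp}\mathfrak m$. Let $Y\subset B_a(C)$ be the preimage of a locally closed subset of $J$ under the sum map. Then*
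$$H^t_c(Y,\pm\mathbb Q)=0\quad\text{for }t>2a-\lfloor a/a_0\rfloor,\qquad\text{where }a_0=2g+\deg\mathfrak m+3 .$$

*Proof.* Put $\pi=\dim J=g+\deg\mathfrak m-1$. The fibre of $\mathrm{Sym}^{a_0}C\to J$ through a divisor $A$ is the affine space $1+H^0(\mathcal O(A-\mathfrak m))$, of dimension $a_0-\pi$ [Ser88, Ch. V].

This fibre is dense in a base point free linear system that maps $\overline C$ birationally onto its image. The monodromy of a general member is the full symmetric group [ACGH85, Ch. III, §1]. So the sign part of $H^*_c$ of any fibre of $C^{a_0}\to J$ lies in degrees at most $2(a_0-\pi)-1$.

Let $\widetilde Y\subset C^a$ be the full preimage of the given subset of $J$, and put $l=\lfloor a/a_0\rfloor$. The group $H_c^*(Y,\pm\mathbb Q)$ is contained in the sign part of $H_c^*(\widetilde Y)$ for the subgroup $(\mathfrak S_{a_0})^l$. Summing within $l$ blocks gives an invariant map
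$$\widetilde Y\to J^l\times C^{a-la_0}.$$
Its non-empty fibres are products of $l$ fibres as above. By the Leray spectral sequence, the sign part vanishes above degree
$$l\,(2a_0-2\pi-1)+2(l\pi+a-la_0)=2a-l .\qquad∎$$

**Lemma 4.3.** *Let $\Gamma$ be a reduced plane cubic. Then $H^t_c(F_\Gamma,\pm\mathbb Q)=0$ for $t>N+\nu(\Gamma)-2$. Moreover:*

1. *If $\Gamma$ is smooth, this cohomology lies in degree $N-1$, where restriction from $B_N(\Gamma)$ identifies it with $\mathrm{Sym}^{N-1}H^1(\Gamma)$.*
2. *If $\Gamma$ is irreducible and nodal, it is one-dimensional and lies in degree $N-1$.*
3. *If $\Gamma$ is singular, it is of Tate type.*

*Proof.* The group $J=\mathrm{Pic}^0\Gamma$ is an elliptic curve, $\mathbb G_m$ or $\mathbb G_a$. Each component $C_i$ of the smooth locus is a $J$-torsor. Put $B=\prod_iB_{d\deg C_i}(C_i)$. Then $F_\Gamma$ is the zero fibre of the sum map $\sigma\colon B\to J$. The translation map $J\times F_\Gamma\to B$ is the pull-back of $[N]\colon J\to J$ along $\sigma$.

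With complex coefficients, $[N]_*\mathbb C$ is a sum of rank one local systems, exactly one of which is trivial. Each of the others pulls back to an external product of non-trivial rank one local systems on the factors $C_i$. Such a local system on an elliptic curve or on $\mathbb G_m$ has no compactly supported cohomology. By the twisted form of (4.1), pull-back is therefore an isomorphism
$$H_c^*(B,\pm\mathbb Q)\cong H_c^*(J)\otimes H^*_c(F_\Gamma,\pm\mathbb Q).$$
All claims now follow from (4.1). ∎

Let $\mathcal C$ be the variety of smooth plane cubics in $X$. Let $j\colon\mathcal C\to\mathcal C'$ be its inclusion in the variety of irreducible plane cubics with at most a node. Both are smooth of dimension $3m+3$. Let $f\colon F\to\mathcal C'$ be the family of the varieties $F_\Gamma$.

**Proposition 4.4.** *The group $H^t_c(F,\pm\mathbb Q)$ vanishes for $t>N+6m+4$. For $t=N+6m+4$, it is the Tate twist of $\mathsf S[N+1]$ that has weight $t$.*

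*Proof.* Let $\mathcal H$ be the first direct image of $\mathbb Q$ from the universal curve over $\mathcal C'$, and put $\mathbb S=\mathrm{Sym}^{N-1}\mathcal H|_{\mathcal C}$. By the Picard–Lefschetz formula, $\mathrm{Sym}^{N-1}\mathcal H=j_*\mathbb S$.

By Lemma 3.4(2), $F$ is closed in the relative configuration space. Restriction gives a map $j_*\mathbb S\to R^{N-1}f_!(\pm\mathbb Q)$. It is an isomorphism over $\mathcal C$, and hence injective. At nodal cubics both stalks have dimension one, so it is an isomorphism everywhere. Thus
$$Rf_!(\pm\mathbb Q)=j_*\mathbb S[1-N].$$

By Poincaré duality, up to a Tate twist, $H_c^{N+6m+5-l}(F,\pm\mathbb Q)$ is dual to $H^l(\mathcal C',j_*\mathbb S)$. The monodromy $\pi_1(\mathcal C)\to\mathrm{SL}_2(\mathbb Z)$ is onto with finite kernel. This is [DL81] for $m=2$, and the general case follows because Grassmannians are simply connected.

So $H^0=0$. The group $H^1$ consists of the classes in $H^1(\mathrm{SL}_2(\mathbb Z),\mathrm{Sym}^{N-1}\mathbb Q^2)$ that vanish on the unipotent local monodromy. This is $\mathsf S[N+1]$, with its Hodge structure of weight $N$ [Zuc79]. Duality gives the stated weight. ∎

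## 5. The spectral sequence

### 5.1. Its terms

Let $T\subset V$ be the closure of the set of $s$ for which $Z(s)$ contains a curve of degree at least three. Put $O=V\setminus T$, so that $U\subset O$. For $s\in O$, the set $Z(s)$ consists of isolated points and possibly a curve of degree at most two.

Let $p\colon\mathcal Z\to O$ be the universal zero locus. Put
$$\mathcal A=Rp_*\mathbb Q,\qquad\mathcal T=\Bigl(\textstyle\bigwedge^K\operatorname{Cone}(\mathbb Q\to\mathcal A)\Bigr)[-K].$$
The complex $\mathcal T$ has a filtration with graded pieces $(\bigwedge^k\mathcal A)[-k]$, for $0\le k\le K$. Up to a shift, its cohomology is a summand of that of the cubical variety formed by the fibre powers of $p$. So the exact sequences below respect mixed Hodge structures [PS08, Ch. 5].

On $U$ we have $\mathcal T=\mathbb Q$. At $s\in O\setminus U$, the stalk is $(\bigwedge^K\widetilde H^*(Z(s)))[-K]$. It lies in degrees at most $K+4$, and it vanishes unless $s$ has at least $K-3$ isolated zeros. By Lemma 3.3,
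$$H_c^{2D-i}(U)\cong H_c^{2D-i}(O,\mathcal T)\qquad\text{for }i\le K-O(1).\tag{5.1}$$

Let $A_k\subset B_k(X)$ be the open set of admissible configurations, and let $\Delta_k\subset A_k$ be the closed set of dependent ones. Let $\mathcal P_k$ be the derived direct image with compact supports of $\pm\mathbb Q$ under
$$\{(s,Z)\in V\times A_k: Z\subset Z(s)\}\longrightarrow V .$$
If $Z(s)$ contains no curve of degree at least three, then
$$(\mathcal P_k)_s=\textstyle\bigwedge^kH^*(Z(s)).\tag{5.2}$$
Indeed, an inadmissible subset of $Z(s)$ has an overfull line or smooth conic. This component meets the rest of $Z(s)$ in at most one point. So the inadmissible subsets contribute nothing, by Lemma 4.1. In particular, the natural map $\mathcal P_k|_O\to\bigwedge^k\mathcal A$ is an isomorphism.

Stratify $\Delta_k$ successively by $\deg\Gamma(Z)$, $|Z\cap\Gamma(Z)|$ and $\delta(Z)$. Over configurations of defect $\delta$, the pairs $(s,Z)$ form a vector bundle of rank $D-r(k-\delta)$.

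Now use the exact sequences for $T\subset V$ and $\Delta_k\subset A_k$. They show that $H_c^*(O,\mathcal T)$ is obtained by finitely many exact sequences from Tate twists of the following *terms*. Here $0\le k\le K$, and $S$ is a stratum of $\Delta_k$ of defect $\delta$. A term has *codegree* $i$ if it contributes to $H_c^{2D-i}(O,\mathcal T)$.

| Type | Term | Codegree $i$ |
|---|---|---|
| (T) | $H^t_c(T,\mathcal P_k)$ | $2D-k-t-1$ |
| (A) | $H^t_c(A_k,\pm\mathbb Q)$ | $(2n+1)k-t$ |
| (D) | $H^t_c(S,\pm\mathbb Q)$ | $(2n+1)k-2r\delta-t$ |
| (D′) | $H^t_c(S,\pm\mathbb Q)$ | $(2n+1)k-t-1$ |

Type (D′) arises from removing $\Delta_k$ from $A_k$. The weights of $H_c^t$ of a variety are at most $t$. So, with its twist,
$$\text{a term of codegree } i \text{ has weights at most } 2D-i-k.\tag{5.3}$$

We estimate the terms with the Leray spectral sequence. If the fibres over a stratum of dimension $e$ have no $H^*_c$ above degree $t$, that stratum contributes nothing above degree $t+2e$.

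### 5.2. Tuples that vanish on curves

**Proposition 5.1.** *Non-zero terms of type (T) have codegree at least $i_0+2$.*

*Proof.* Put $R=(m+1)K$, and let $T_1$ be the closure of $\{s:\operatorname{rk}Z(s)\ge R\}$. Choosing $R$ independent zeros shows that $\operatorname{codim}T_1\ge R$. The stalks of $\mathcal P_k$ lie in degrees at most $2mk$. So $T\cap T_1$ contributes only in codegree
$$i\ge2R-(2m+1)K-1=K-1.$$

A curve of degree $e$ has rank at least $\sum_{j=0}^d\min(e,j+1)$, as one sees from a general hyperplane section. So for $s\notin T_1$, the set $Z(s)$ consists of isolated points and possibly a curve $\Gamma$ of degree $e=O(1)$. Let $s\in T\setminus T_1$.

Suppose first that $e\le2$. By the definition of $T$, the tuple $s$ vanishes on a limit of curves of bounded degree at least three. This scheme has rank at least $3d-O(1)$. By (5.2), the stalk lies in degrees at most four, and it vanishes unless $s$ has at least $k-4$ isolated zeros. By Lemma 3.3, such $s$ have codimension at least $3rd+k-O(1)$. They contribute in codegree $i\ge6rd-O(1)$.

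Suppose now that $e\ge3$, and that $\Gamma$ moves in a family $\mathcal F$. An admissible subset of $Z(s)$ consists of $b$ isolated zeros and $a=k-b\le ed$ points on $\Gamma$. By Lemma 4.1, such subsets contribute to the stalk in degrees at most $a+\nu$. By Lemma 3.3, the tuples in question have codimension at least $r\operatorname{rk}\Gamma+b-\dim\mathcal F$. Hence
$$i\ge2r\operatorname{rk}\Gamma-2a+b-2(\dim\mathcal F+\nu).\tag{5.4}$$
For $e\ge4$, this is at least $8nd-O(1)$. For $e=3$, Lemma 3.4(1) gives
$$i\ge6nd-6m-8=i_0+2n-2\ge i_0+2 .\qquad∎$$

### 5.3. Admissible configurations

**Proposition 5.2.** *The terms of type (A) with $k\le m+1$ add up to a copy of $\Lambda$, graded by codegree. The other non-zero terms of type (A) have codegree at least $i_0+2$.*

*Proof.* For $k\le m+1$ we have $A_k=B_k(X)$, and (4.1) gives the first claim. Let $k>m+1$, so that $H^*_c(B_k(X),\pm\mathbb Q)=0$.

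Let $A^{(e)}\subset B_k(X)$ be the open set of configurations with no overfull cycle of degree at most $e$. Over $A^{(e-1)}$, every overfull cycle of degree $e$ is an irreducible curve. So the pairs consisting of a configuration and such a cycle form a variety with a finite map $q$ to $A^{(e-1)}$. The Koszul complex
$$\mathbb Q\to q_*\mathbb Q\to\textstyle\bigwedge^2q_*\mathbb Q\to\cdots$$
resolves the extension by zero of $\mathbb Q$ from $A^{(e)}$.

Apply this for decreasing $e$, starting from $e=8n$. We find that $H^*_c(A_k,\pm\mathbb Q)$ is built from the cohomology of the varieties
$$\{(\Gamma,Z):\text{every component of the curve }\Gamma\text{ is overfull for }Z\},$$
shifted up by $\nu(\Gamma)$. The coefficients are $\pm\mathbb Q$, twisted by a rank one local system on the space of curves $\Gamma$. By $(*)$, $\deg\Gamma=O(1)$.

The fibre over $\Gamma$ is stratified by products of a counting stratum of $B_a(\Gamma)$ with $B_b(X\setminus\Gamma)$, where $a+b=k$. If $\deg\Gamma\le2$, it has no cohomology by Lemma 4.1. In general, the same lemma gives
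$$i\ge2na+(2n+1-2m)b-2(\dim\mathcal F+\nu).\tag{5.5}$$
Every form through $Z\cap\Gamma$ vanishes on $\Gamma$, so $a\ge\operatorname{rk}\Gamma$. For $\deg\Gamma\ge4$ we get $i\ge8nd-O(1)$. For $\deg\Gamma=3$, Lemma 3.4(1) gives $i\ge6nd-6m-8\ge i_0+2$. ∎

### 5.4. Dependent configurations

**Proposition 5.3.** *Terms of types (D) and (D′) occur only for $k\ge N$. Non-zero terms of type (D′) have codegree at least $i_0+2$. Non-zero terms of type (D) have codegree at least $i_0+1$, with one possible exception. This term has $k=N$ and codegree $i_0$. It is the Tate twist of $\mathsf S[N+1]$ of weight $2D-i_0-N$.*

*Proof.* The first claim follows from Lemmas 3.4 and 3.5. The codegree of a term of type (D′) exceeds that of the corresponding term of type (D) by at least $2r-1$. So it suffices to treat type (D).

Map a stratum $S$ to the space of pairs
$$(\Gamma,Z'')=(\Gamma(Z),\,Z\setminus\Gamma(Z)).$$
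This map is continuous with algebraic graph, so we may treat it as a morphism. Put $a=|Z\cap\Gamma|$ and $b=|Z''|$. By Corollary 3.2, $\delta=O(1)$.

*The fibres.* Fix $(\Gamma,Z'')$. Let $\mathcal N$ be the set of irreducible curves $C\not\subset\Gamma$, of degree at most $E$, that contain at least $d-3^E\gamma-E^2$ points of $Z''$. By $(*)$, it has $O(1)$ elements. Choose a set $P\subset\Gamma$ of $O(1)$ points that meets every component. We also require $P$ to contain the singular points of $\Gamma$ and its intersections with the members of $\mathcal N$.

Consider $Z=Z'\cup Z''$ with $Z'\in B_a(\Gamma)$. An overfull irreducible curve is a component of $\Gamma$ or a member of $\mathcal N$. If $Z$ is admissible, the same holds for each component of a nearly full curve. So the counting stratum of $Z'$ determines whether $Z$ is admissible with largest nearly full curve $\Gamma$. When it is, $\delta(Z)=\delta(Z')$ by Lemma 3.5.

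Thus the fibre is cut out in a union of counting strata by the condition $\delta(Z')=\delta$.

In each of these strata, some component $C$ of $\Gamma\setminus P$ carries $a_1\ge d/2$ points. Fix the other points of $Z'$. Then $\delta(Z')=h^1(\mathcal I_{Z'}(d))$ depends only on the line bundle on $\Gamma$ defined by these $a_1$ points.

Let $\mathfrak m$ be a modulus on the smooth completion $\overline C$, supported on $\overline C\setminus C$ and at least as large as the conductor of $\Gamma$. We can take it of degree $O(1)$. A function congruent to $1$ modulo $\mathfrak m$, extended by $1$ on the other components, is a unit on $\Gamma$ near $P$. So the line bundle depends only on the sum of the $a_1$ points in the generalised Jacobian.

By Lemma 4.2, there is a constant $\varepsilon>0$ such that the fibre has no cohomology above degree $2a-\varepsilon d$.

*The case $\deg\Gamma\ge4$.* Here $a\ge4d-O(1)$, and the base has dimension at most $mb+O(1)$. Since $n\ge2$,
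$$i\ge(2n-1)a+\varepsilon d-O(1)\ge6nd+\varepsilon d-O(1).$$

*The case $\deg\Gamma=3$ and $\mathcal N\neq\emptyset$.* Here $a=N$, and $a_2\ge d-O(1)$ points of $Z''$ lie on a curve of bounded degree. The base has dimension at most $m(b-a_2)+a_2+O(1)$. Hence
$$i\ge(2n-1)(a+a_2)+\varepsilon d-O(1)\ge6nd+\varepsilon d-O(1).$$

*The case $\deg\Gamma=3$ and $\mathcal N=\emptyset$.* By Lemma 3.4, $\Gamma$ is a plane cubic, $\delta=1$, and the fibre is $F_\Gamma$. Lemma 4.3 gives
$$i\ge i_0+6m+6-2\dim\mathcal F-\nu+b .\tag{5.6}$$
The right side is $i_0-1+b$ for smooth cubics and $i_0+1+b$ for irreducible nodal cubics. It is at least $i_0+2+b$ for all other plane cubics.

Only $b\le1$ remains, and then $\mathcal N$ is always empty. For $b=1$ and smooth $\Gamma$, the base is smooth and connected, with monodromy $\mathrm{SL}_2(\mathbb Z)$. Its top compactly supported cohomology with coefficients in $\mathrm{Sym}^{N-1}H^1(\Gamma)$ vanishes, so $i\ge i_0+1$.

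For $b=0$, the part of $\Delta_N$ over $\mathcal C'$ is the open set $F$. Its complement contributes only in codegree at least $i_0+2$. Codegree $i_0$ corresponds to $t=N+6m+4$, and Proposition 4.4 completes the proof. ∎

## 6. Proof of Theorem A

### 6.1. Parts (1) and (2)

By Poincaré duality and (5.1), $H^i(U)$ is dual to $H_c^{2D-i}(O,\mathcal T)(D)$ for $i\le i_0+1$.

By Propositions 5.1–5.3, the terms of codegree less than $i_0$ add up to $\Lambda$. Hence $\dim H^i(U)\le\dim\Lambda^i$ for $i<i_0$. Proposition 2.1 gives equality, which proves part (1).

There are no terms of codegree $i_0-1$, because $\Lambda$ lies in bounded degrees. The only term of codegree $i_0$ is pure of weight $2D-i_0-N$. All terms of codegree $i_0+1$ have $k\ge N$, so by (5.3) their weights are smaller. Thus the term of codegree $i_0$ survives unchanged.

Dualising, $H^{i_0}(U)$ is the Tate twist of $\mathsf S[N+1]$ of weight $i_0+N$. This proves part (2).

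### 6.2. Part (3)

Let $d$ be even, and put
$$w=2D-(2n+1)N+6m+5 .$$
We compute the Euler characteristic of $H_c^*(U)$ in the Grothendieck group of mixed Hodge structures. We discard all Hodge components of weight less than $w$, and all those with $|p-q|<d$. Since $K\ge(2n+1)N+d$, (5.1) shows that it suffices to add up the terms.

The estimates of Section 5 were made separately over strata of the base. So we may apply (5.3) to each piece, and discard those with $i+k>(2n+1)N$.

By the proofs of Propositions 5.1–5.3, only the pieces covered by (5.4), (5.5) and (5.6) with $\deg\Gamma=3$ remain. These inequalities force $a=N+O(1)$ and $b=O(1)$. In particular, all remaining pieces have codegree $6nd+O(1)$.

Suppose that $\Gamma$ is not a smooth plane cubic. Then its components are rational, and the configuration spaces that occur over $\Gamma$ have cohomology of Tate type. Since $\Gamma$ varies in dimension $O(1)$, the resulting Hodge components have $|p-q|=O(1)$.

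For type (T), this argument requires that $s$ range over a full vector space. We may indeed let it range over all tuples vanishing on $\Gamma\cup Z''$. The tuples so added lie in $T_1$ or vanish on a larger curve, so they have codimension at least $4rd-O(1)$ in $V$. By Lemma 4.1, they contribute weights at most $2D-8rd+N+O(1)<w$.

It remains to add up the pieces over a smooth plane cubic $\Gamma$. Write $\mathbb L=[\mathbb Q(-1)]$, $x=\mathbb L^{-r}$ and $\sigma_j=[\mathrm{Sym}^jH^1(\Gamma)]$. For a variety $Y$, put
$$\lambda(Y)=\sum_k(-1)^k[H_c^*(B_k(Y),\pm\mathbb Q)]\,x^k .$$
By (4.1), $\lambda(X\setminus\Gamma)=\lambda(X)/\lambda(\Gamma)$, where
$$\lambda(X)=\prod_{j=0}^m(1-\mathbb L^jx),\qquad\lambda(\Gamma)=\frac{(1-x)(1-\mathbb Lx)}{1-\sigma_1x+\mathbb Lx^2}=\sum_a\alpha_ax^a .$$
Here $\alpha_a=\sigma_a-(1+\mathbb L)\sigma_{a-1}+\mathbb L\sigma_{a-2}$.

The contribution of $\Gamma$ is $\mathbb L^D\lambda(X\setminus\Gamma)\,\Phi$, with
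$$\Phi=-\sigma_{N-1}(x^{N-1}-x^N)-\sum_{a>N}\alpha_ax^a-x^N\sum_{a\le N}\alpha_a .$$
The first summand comes from types (D) and (D′), by Lemma 4.3. The second comes from type (A), and the third from type (T). We have extended the sums to all $a$ and $b$, which adds only weights less than $w$.

Collecting coefficients gives
$$\Phi=-(1-x)(1-\mathbb Lx)\sum_{j\ge N-1}\sigma_jx^j .$$
Since $\sigma_{j}=\sigma_1\sigma_{j-1}-\mathbb L\sigma_{j-2}$, the contribution of $\Gamma$ equals
$$\mathbb L^D\lambda(X)\bigl(-\sigma_{N-1}x^{N-1}+\mathbb L\,\sigma_{N-2}\,x^N\bigr).$$

Finally we sum over $\Gamma\in\mathcal C$. The Euler characteristic of $\mathcal C$ with coefficients in $\mathrm{Sym}^jH^1$ is $[\mathrm{Gr}(3,m+1)]\,[\mathrm{PGL}_3]$ times that of $\mathcal M_{1,1}$. By the Eichler–Shimura isomorphism, the latter is $0$ for odd $j$ and $-[\mathsf S[j+2]]-1$ for even $j>0$. As $N$ is even, we obtain
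$$[H^*_c(U)]\equiv-\mathbb L^{D+1-rN}\,\lambda(X)\,[\mathrm{Gr}(3,m+1)]\,[\mathrm{PGL}_3]\,[\mathsf S[N]] .$$

The top weight on the right is $w$, and its part of that weight is a Tate twist of $-[\mathsf S[N]]\ne0$. So $H^*(U)$ has a non-zero Hodge component with $p-q=N-1$. This component comes from one of the remaining pieces, so it lies in degree $6nd+O(1)$. By parts (1) and (2), and since the terms that make up $\Lambda$ are of Tate type, that degree exceeds $i_0$. ∎
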